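\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HFKh}{\widehat{\mathrm{HFK}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\del}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\gh}{\widehat{g}}

\begin{document}

\title{Flux, mutation and the Seifert genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how Conway mutation changes the Seifert genus of a knot, or equivalently the top Alexander grading of its knot Floer homology. To each oriented tangle we assign a \emph{flux}, an integer multiple of a curve on its boundary, and we prove that the change in genus is an explicit pairing of two fluxes. The same formula governs the Thurston norm under genus 2 mutation. We also prove that no sequence of Conway mutations can more than double the genus. In fact, there is a mutation class containing knots of genera $g<h$ if and only if $g\geq 2$ and $h\leq 2g$. As an application, in a twist family of positive mutants the genera agree with at most one exception.
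\end{abstract}

\maketitle

\section{Introduction}

A basic question about Conway mutation is how it affects the Seifert genus. The Kinoshita--Terasaka and Conway knots have genera 2 and 3, and they belong to families of mutants with genera $r$ and $2r-1$ \cite{Gabai,OS-mutation}. Since the genus is the top Alexander grading of $\HFKh$ \cite{OS-genus}, the bigraded knot Floer groups change as well. In the other direction, Lambert-Cole proved that positive mutants acquire the same $\HFKh$, and hence the same genus, after sufficiently many twists \cite{LC}. Zibrowius then proved that the $\delta$-graded groups over $\mathbb{F}_2$ are always preserved \cite{Zib}. So only the Alexander grading can move, and one would like to know when it moves and how far.

In this paper, we answer both questions for the top grading. For the smooth 4-genus, Kim and Livingston showed that every pair of values is realized by mutants \cite{KL}. For the Seifert genus there are computations for arborescent and Montesinos knots \cite{Gabai,HM}, but we know of no earlier general bound. A mutation is called \emph{positive} if it respects the orientations of both tangles.

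\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item Suppose that $K,K'\subset S^3$ are related by a finite sequence of Conway mutations. Then
\[g(K')\leq 2g(K).\]
Moreover, if $g(K)=1$ then $g(K')=1$.
\item For all integers $2\leq g<h\leq 2g$, there are prime knots of genera $g$ and $h$ that differ by one positive mutation.
\end{enumerate}
\end{theorem}

Note that the constant does not depend on the number of mutations, and that the mutation spheres need not be disjoint.

For a single mutation there is an exact formula. A \emph{waist} of an oriented 2-string tangle is a simple closed curve on its boundary with one incoming and one outgoing endpoint on each side. For isotopy classes $c_1,c_2$ of cooriented waists and integers $k_1,k_2\geq 0$, set
\[
\langle k_1c_1,k_2c_2\rangle=
\begin{cases}
\min(k_1,k_2) & \text{if } c_2=c_1,\\
-\min(k_1,k_2) & \text{if } c_2=-c_1,\\
0 & \text{otherwise.}
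\end{cases}
\]

\begin{theorem}\label{thm:formula}
Every oriented 2-string tangle $T$ has an invariant $\kappa(T)$, its \emph{flux}, which is a multiple of a cooriented waist and has the following property. If $K=T_1\cup T_2$ is an oriented knot and $K'$ is its positive mutant, then
\[g(K')-g(K)=\langle\kappa(T_1),\kappa(T_2)\rangle.\]
The other two mutants along this sphere have genera $g(K)$ and $g(K')$, in some order.
\end{theorem}

Thus each tangle singles out at most one slope, and the genus changes exactly when the gluing matches these slopes. This replaces the hypothesis $|n|\gg0$ in the genus statement of \cite[Theorem 1.2]{LC} by an optimal one.

\begin{corollary}\label{cor:twist}
Let $K,K'$ be positive mutants. Let $K_n,K_n'$ be obtained by inserting $n$ full twists in two coherently oriented strands next to the mutation sphere. Then $g(K_n)=g(K'_n)$ for all $n\in\ZZ$ with at most one exception. In particular, the twisted Kinoshita--Terasaka and Conway knots of \cite{LC} have equal genera for every $n\neq0$.
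\end{corollary}

The formula is not special to knots. Let $M$ be a compact, connected, orientable, irreducible 3-manifold whose boundary is empty or consists of incompressible tori. Let $S$ be a closed incompressible surface of genus 2 that separates $M$ into $X_1$ and $X_2$. Regluing by the hyperelliptic involution $\iota$ gives the \emph{genus 2 mutant} $M^\iota$. If $\phi\in H^1(M;\ZZ)$ has restrictions $\phi_1,\phi_2$, let $\phi^\iota\in H^1(M^\iota;\ZZ)$ be the class with restrictions $\phi_1,-\phi_2$. A waist of $S$ is an essential separating curve.

\begin{theorem}\label{thm:genus2}
Each triple $(X_i,S,\phi_i)$ has a flux $\kappa_i$, and the Thurston norms satisfy
\[\|\phi^\iota\|-\|\phi\|=2\langle\kappa_1,\kappa_2\rangle.\]
If $M$ is the exterior of a knot $K\subset S^3$, then the genus 2 mutant $K^\iota$ satisfies $g(K^\iota)\leq 2g(K)$.
\end{theorem}

Both formulas follow from Theorem \ref{thm:flux}. It says that the least complexity of a surface with $k$ copies of a waist in its boundary is a V-shaped function of $k$, and that the vertex is away from $k=0$ for at most one waist. The proof combines a parity argument with the exchange method of Scharlemann--Thompson and Kakimizu \cite{ST,Kakimizu}; see also \cite{PS}. To handle sequences of mutations, we construct a mutation invariant $\gh$ of prime knots with $g\leq\gh\leq2g$ (Theorem \ref{thm:ghat}). That part borrows the picture of intersecting Conway spheres from Bonahon and Siebenmann \cite{BS}, and the practice of normalizing a surface against an axis from Hatcher and Oertel \cite{HO}.

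\section{Surfaces and flux}

A \emph{tangle} is a 3-ball containing two disjoint properly embedded arcs. It is \emph{essential} if its four-holed boundary sphere is incompressible in its exterior. Throughout this section, $(X,S,\phi)$ is a \emph{piece} of one of the following two types.
\begin{itemize}
\item[(T)] $X$ is the exterior of an oriented essential tangle, $S\subset\del X$ is the four-holed sphere, and $\phi\in H^1(X;\ZZ)$ is $1$ on both oriented meridians. We write $A$ for the two annuli making up the rest of $\del X$.
\item[(G)] $X$ is compact, connected, orientable and irreducible, with incompressible boundary consisting of a genus 2 surface $S$ and possibly some tori. The class $\phi\in H^1(X;\ZZ)$ is arbitrary, and $A=\emptyset$.
\end{itemize}
Isotopies of $X$ preserve $A$ setwise. In both types, two disjoint waists are isotopic.

\subsection{Traces}

A \emph{$\phi$-surface} is a properly embedded, cooriented surface $F\subset X$ that is dual to $\phi$ and meets each component of $A$ in one spanning arc. For a union $Z$ of components of $F$, set
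\[e(Z)=-\chi(Z)+\tfrac12|Z\cap A|.\]
A component with $e<0$ is a sphere, a disk missing $A$, or a disk meeting $A$ once. The last kind would make a strand boundary-parallel, which is impossible in an essential tangle. The first two kinds vanish in $H_2(X,\del X)$, and we call them \emph{trivial}. Let $x(F)$ be the sum of $e$ over the nontrivial components. A \emph{minimizer} is a $\phi$-surface with $x$ as small as possible.

The \emph{trace} of $F$ is the isotopy class of the cooriented 1-manifold $F\cap S$, after deleting trivial circles and cancelling parallel circles with opposite coorientations. Every 1-manifold that is dual to $\phi|_S$ and meets each component of $\del S$ once occurs as $F\cap S$, as one sees by extending a map $S\to S^1$ over $X$. So the set of traces depends only on $(S,\phi|_S)$.

For a cooriented waist $c$, let $k_c(F)$ be the signed number of circles of $F\cap S$ parallel to $c$. Suppose that $F\cap S$ can be isotoped off $c$. On each side of $c$, the rest of the trace is determined by $\phi$. It is one arc in a pair of pants in type (T), and a possibly empty family of coherent nonseparating circles in a one-holed torus in type (G). The trace therefore depends only on $c$ and $k=k_c(F)$, and we denote it by $\gamma(c,k)$. Every trace containing a waist has this form. In type (T) all traces do, since $F\cap S$ contains two arcs joining incoming ends to outgoing ends.

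Define
\[f(\gamma)=\min\{x(F): F\text{ has trace }\gamma\},\qquad f(c,k)=f(\gamma(c,k)).\]
Without increasing $x$, we can cap off the circles of $\del F$ that are trivial in $\del X$, discard trivial components, and then join adjacent, oppositely cooriented parallel circles of $\del F$ in $\del X\setminus A$ by annuli. We call the result \emph{reduced}. Thus $f(\gamma)=e(F)$ for some reduced $F$ with $F\cap S=\gamma$.

\begin{lemma}\label{lem:step}
A surface with $F\cap S=\gamma(c,k)$ can be modified in a collar of $S$ so that $e$ increases by $1$ and the trace becomes either one of $\gamma(c,k\pm1)$. Moreover,
\[|f(c,k+1)-f(c,k)|=1.\]
\end{lemma}

\begin{proof}
Position $c$ so that one side $H$ of it contains none of the $|k|$ circles. If $F$ misses $H$, add a pushed-in copy of $H$ with either coorientation. Otherwise, the component of $H\setminus F$ containing $c$ abuts both a positive and a negative side of $F$. Choose one of these sides, and attach a band along an arc that leaves it, runs once parallel to $c$, and returns to it. This splits off a copy of $c$, and the two choices give the two coorientations.

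It follows that $|f(c,k+1)-f(c,k)|\leq1$. If $F$ is reduced with trace $\gamma(c,k)$, then $|\del F|-|k|$ depends only on $c$ and $\phi$. Since $\chi(F)\equiv|\del F|\pmod 2$, the difference $f(c,k+1)-f(c,k)$ is odd.
\end{proof}

\subsection{Descent to a minimizer}

Let $F,G$ be transverse $\phi$-surfaces that are disjoint on $A$. They are dual to the same class, so there is a locally constant function
\[d\colon X\setminus(F\cup G)\to\ZZ\]
that increases by $1$ on crossing $F$ positively and decreases by $1$ on crossing $G$ positively. We call $F$ and $G$ \emph{adjacent} if they can be isotoped so that $d$ takes at most two values. In that position they are disjoint, because $d$ takes three values near any curve of intersection.

\begin{lemma}\label{lem:adjacent}
If $F$ and $G$ are adjacent, then $|k_c(F)-k_c(G)|\leq1$ for every waist $c$. If $k_c(F)\neq k_c(G)$, then both traces have the form $\gamma(c,\cdot)$.
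\end{lemma}

\begin{proof}
The circles of $(F\cup G)\cap S$ parallel to $c$ lie in an annulus that otherwise contains only trivial circles. The change in $d$ across this annulus is $k_c(F)-k_c(G)$. If it is nonzero, one surface contains a copy of $c$, and a parallel copy misses both surfaces.
\end{proof}

\begin{proposition}\label{prop:descent}
There is a minimizer $G$ with the following property. Every $\phi$-surface $F$ begins a sequence $F=F_0,F_1,\dots,F_n=G$ in which $F_{i+1}$ is adjacent to $F_i$ and $x(F_{i+1})\leq x(F_i)$.
\end{proposition}

\begin{proof}
A \emph{surgery disk} for $F$ is a disk $D\subset X\setminus A$ such that $\delta=D\cap F$ is either $\del D$, or an arc of $\del D$ whose complementary arc is $D\cap\del X$. A circle or arc in $F$ is \emph{trivial} if it bounds, respectively cuts off, a disk in $F$ that misses $A$. Surgery along $D$ produces an adjacent $\phi$-surface and does not increase $x$. If $\delta$ is nontrivial in the component $Z$ containing it and $e(Z)>0$, then $x$ strictly decreases. If $\delta$ is nontrivial and $e(Z)=0$, then surgery turns $Z$ into trivial components, so $Z$ is null-homologous and misses $A$.

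Let $G$ be a minimizer with the fewest components. By the previous paragraph, every surgery disk for $G$ meets it in a trivial curve.

Make $F$ transverse to $G$ and disjoint from it on $A$. We induct first on the number of values of $d$ and then on $|F\cap G|$. If $d$ takes at most two values, then $F$ is adjacent to $G$ and we are done.

Suppose that some component of $F\cap G$ is trivial in $G$. An innermost circle or outermost arc gives a surgery disk $D\subset G$ for $F$. Surgery along $D$ lowers $|F\cap G|$ and creates no new value of $d$, so the induction applies.

Now suppose that no component of $F\cap G$ is trivial in $G$. Then none is trivial in $F$, since an innermost or outermost one would give a surgery disk for $G$. Cut both surfaces along $F\cap G$, and extend $e$ additively by counting each cut arc like an arc in $A$. Every resulting part that touches a cut has $e\geq0$.

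Let $R$ be the closure of the set where $d$ is largest. Its frontier consists of a subsurface $F_R\subset F$, cooriented into $R$, and a subsurface $G_R\subset G$, cooriented out of $R$. Along a curve of $F\cap G$, the set $R$ occupies at most one of the four quadrants. Hence
\[F'=(F\setminus F_R)\cup G_R,\qquad G'=(G\setminus G_R)\cup F_R\]
are embedded and dual to $\phi$. On each component of $A$ the two arcs are kept or swapped, so $F'$ and $G'$ are $\phi$-surfaces. No new trivial components appear, and therefore
\[x(F')+x(G')=x(F)+x(G).\]
Since $G$ is a minimizer, $x(F')\leq x(F)$.

Push $F'$ slightly in its positive direction. It then cobounds a region with $F$, namely $R$ together with a collar, so it is adjacent to $F$. For the pair $(F',G)$, the function $d$ has dropped by $1$ on $R$, and it equals $\max d-2$ in the thin layer next to $G_R$. As $d$ took at least three values before, it now takes fewer. This completes the induction.
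\end{proof}

\subsection{The flux}

\begin{theorem}\label{thm:flux}
For each cooriented waist $c$, all minimizers have the same value $\kappa_c$ of $k_c$. Furthermore,
\begin{enumerate}
\item $f(c,k)=f(c,\kappa_c)+|k-\kappa_c|$ for all $k\in\ZZ$, and
\item if $\kappa_c\neq0$, then $f(\gamma)\geq f(c,0)$ for every trace $\gamma$ that contains no copy of $\pm c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $G$ from Proposition \ref{prop:descent} and set $\kappa_c=k_c(G)$. Let $k>\kappa_c$, and let $F$ realize $f(c,k)$. By Lemma \ref{lem:adjacent}, the sequence from $F$ to $G$ has a step where $k_c$ drops from $k$ to $k-1$, and the surface after this step has trace $\gamma(c,k-1)$. Thus $f(c,k-1)\leq f(c,k)$, and Lemma \ref{lem:step} gives $f(c,k)=f(c,k-1)+1$. The case $k<\kappa_c$ is symmetric. This proves (1).

For (2), let $F$ realize $f(\gamma)$. The sequence from $F$ to $G$ has a step where $k_c$ changes from $0$ to $\pm1$. The surface before this step has trace $\gamma(c,0)$, so $f(c,0)\leq f(\gamma)$.

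Finally, let $F$ be any minimizer. If $k_c(F)\neq0$, then $k_c(F)=\kappa_c$ by (1). If $k_c(F)=0$ and $\kappa_c\neq0$, then $x(F)\geq f(c,0)>f(c,\kappa_c)$, which is impossible.
\end{proof}

Up to coorientation, there is at most one waist with $\kappa_c\neq0$. The \emph{flux} of the piece is $\kappa=\kappa_c\,c$ for this waist, and is $0$ if there is none. An inessential tangle is assigned flux $0$.

\section{Mutant pairs}

Throughout this section, $(X_1,S,\phi_1)$ and $(X_2,S,\phi_2)$ are pieces of the same type, glued along $S$ so that $\phi_1|_S=\phi_2|_S$. We write $f_i$ and $\kappa_i$ for their invariants. In type (T) we assume that the result is a knot $K$ and set $x=2g(K)-1$. In type (G) we let $x$ be the Thurston norm \cite{Thurston} of the unique class restricting to $\phi_1$ and $\phi_2$.

\subsection{The genus formula}

Let $x_0$ be the minimum of $f_1+f_2$ over the traces that contain no waist.

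\begin{proposition}\label{prop:gluing}
We have
\[x=\min_\gamma\big(f_1(\gamma)+f_2(\gamma)\big)=x_0-2\max\big(\langle\kappa_1,\kappa_2\rangle,0\big).\]
\end{proposition}

\begin{proof}
Reduced surfaces $F_1,F_2$ with the same trace glue to a surface $F$ without sphere or disk components, and $-\chi(F)=e(F_1)+e(F_2)$. In type (T) its boundary is one longitude, so it contains a Seifert surface. Hence $x\leq\min(f_1+f_2)$. Conversely, start with a surface realizing $x$. Compress it to remove the circles that are trivial in $S$, and discard spheres and disks. Its two halves then have no trivial components, which gives the reverse inequality.

Every trace containing a waist is some $\gamma(c,k)$. By Theorem \ref{thm:flux}(1), the function $f_1(c,k)+f_2(c,k)$ is minimized at $k=0$ unless $\kappa_1$ and $\kappa_2$ are nonzero multiples of $c$ with the same sign. In that case its minimum is smaller than its value at $0$ by $2\langle\kappa_1,\kappa_2\rangle$, and its value at $0$ is $x_0$ by Theorem \ref{thm:flux}(2).
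\end{proof}

A Conway sphere is \emph{essential} if both of its tangles are. We will use Lickorish's theorem that a knot made of two essential, locally unknotted tangles is prime \cite{Lickorish}. It gives the following standard reduction.

\begin{lemma}\label{lem:prime}
Let $K'$ be a Conway mutant of $K$. Their prime summands can be matched so that all pairs agree up to orientation, except for at most one pair related by mutation along an essential sphere. If the original sphere is inessential, then all pairs agree.
\end{lemma}

\begin{proof}
Remove all local knots from the two tangles. Up to orientation, these contribute the same summands to $K$ and $K'$. An inessential tangle becomes rational in this process. If either remaining tangle is rational, the mutation extends over it and the remaining knots agree. Otherwise both tangles are essential, and both remaining knots are prime.
\end{proof}

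\begin{proof}[Proof of Theorem \ref{thm:formula}]
By Lemma \ref{lem:prime}, we may assume that both tangles are essential. Each of the three mutations $\rho$ satisfies $\rho^*\phi=\epsilon\phi$ on $S$, with $\epsilon=\pm1$. Let $\sigma$ act on traces by applying $\rho$ and multiplying coorientations by $\epsilon$. Mutation replaces $f_2$ by $f_2\circ\sigma$ and $\kappa_2$ by $\sigma\kappa_2$.

The map $\rho$ preserves each unoriented waist up to isotopy, and the coorientations of the arcs of a trace are determined by $\phi$. So $\sigma$ fixes every $\gamma(c,0)$, and $x_0$ is the same for all four knots.

The positive mutation has $\epsilon=1$ and exchanges the two incoming ends. It therefore exchanges the sides of every waist, and $\sigma\kappa_2=-\kappa_2$. The formula now follows from Proposition \ref{prop:gluing}. The other two mutations have $\epsilon=-1$, and exactly one of them exchanges the sides of a given waist. So one fixes $\kappa_2$ and the other negates it.
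\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:twist}]
Inserting the twists changes the gluing map by $t^n$, where $t$ is the Dehn twist about a curve enclosing two incoming ends. This curve is not a waist, so it intersects every waist $c$ essentially, and the curves $t^n(c)$ are pairwise nonisotopic. Hence $\langle\kappa_1,t^n\kappa_2\rangle\neq0$ for at most one $n$. For the Kinoshita--Terasaka and Conway knots, the exception is $n=0$.
\end{proof}

\subsection{Genus 2 mutation}

The involution $\iota$ preserves every simple closed curve up to isotopy. It reverses the nonseparating curves and preserves the orientation of the separating ones \cite{HS}. A genus 2 mutant of a knot exterior $E(K)\subset S^3$ is again the exterior of a knot in $S^3$ \cite{Ruberman,DGST}.

\begin{proof}[Proof of Theorem \ref{thm:genus2}]
Let $\sigma$ act on traces by applying $\iota$ and reversing coorientations. It fixes each trace without waists and sends $\gamma(c,k)$ to $\gamma(c,-k)$. So mutation preserves $x_0$ and negates $\kappa_2$, and the formula follows from Proposition \ref{prop:gluing}.

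Now let $M=E(K)$, with $\phi$ a generator, and suppose that $g(K^\iota)>g(K)$. Then $\kappa_i=k_ic$ with $k_1,k_2>0$. Let $G_i\subset X_i$ be a reduced minimizer with the fewest components. Glue $G_1$ to $G_2$ along the nonseparating circles of their traces. The resulting surface $Z$ has $k_1+k_2+1$ boundary circles, one of which is the longitude.

We claim that $Z$ is connected. A component $Z'$ missing the longitude determines cohomology classes on $X_1$ and $X_2$. These agree on $S$ because $c$ is null-homologous, so they come from a class on $E(K)$. That class vanishes on the meridian and is therefore zero. We could then delete $Z'\cap X_i$ from $G_i$, contrary to our choice.

Consequently $e(G_1)+e(G_2)=-\chi(Z)\geq k_1+k_2-1$, and
\[2g(K)-1=e(G_1)+e(G_2)+|k_1-k_2|\geq2\max(k_1,k_2)-1.\]
Thus $g(K^\iota)=g(K)+\min(k_1,k_2)\leq 2g(K)$.
\end{proof}

\subsection{Tangles with prescribed flux}

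Let $T$ be an oriented tangle with a waist $c$. Close it up with the rational tangle whose strands are separated by a disk with boundary $c$. This gives an oriented link $L$ with $n\in\{1,2\}$ components. The added ball is a regular neighborhood of an arc $\eta$ joining its two strands, and $c$ is a meridian of $\eta$. Conversely, $(L,\eta)$ determines $(T,c)$. Intersections with $\eta$ will always mean transverse intersections with its interior.

\begin{lemma}\label{lem:lower}
Let $T$ be essential. Then $f(c,k)\geq|k|+1-n$. If equality holds, then $L$ bounds disjoint disks meeting $\eta$ in at most $|k|$ points. If $n=2$, then $f(c,k)\geq1$ for all $k$.
\end{lemma}

\begin{proof}
Let $F$ be reduced with trace $\gamma(c,k)$. Cap its $|k|$ circles with meridian disks of $\eta$ and its two arcs with half-disks. We obtain a surface $\widehat F$ bounded by $L$, with
\[e(F)=|k|+1-\chi(\widehat F).\]
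A closed component of $\widehat F$ separates $S^3$ and meets $\eta$ coherently, so it meets $\eta$ at most once. It is not a sphere, since $F$ has no sphere or disk components missing $A$. Hence $\chi(\widehat F)\leq n$, and equality forces the components with boundary to be $n$ disks.

If $n=2$, the two arcs of $F\cap A$ lie on different circles of $\del F$. A component containing one of them has $e\geq\frac12$, and a component containing both has $e\geq1$.
\end{proof}

\begin{proposition}\label{prop:genusone}
Every Conway mutant of a knot of genus $1$ has genus $1$.
\end{proposition}

\begin{proof}
We may assume that the sphere is essential, so all mutants are nontrivial. If some mutant has larger genus, then $x<x_0$. So $1=f_1(c,k)+f_2(c,k)$ for some waist $c$ and some $k\neq0$. Because $K$ is connected, its two tangles match incoming ends with outgoing ends in the two different ways. Therefore $n=2$ for one tangle and $n=1$ for the other. Lemma \ref{lem:lower} gives $1\geq1+|k|$, a contradiction.
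\end{proof}

For $k\geq1$, call $(L,\eta)$ \emph{$k$-tight} if $L$ bounds disjoint disks meeting $\eta$ in $k$ points of the same sign, but bounds no disjoint disks meeting $\eta$ in fewer points.

\begin{lemma}\label{lem:tight}
If $(L,\eta)$ is $k$-tight, then $T$ is essential and locally unknotted. For one coorientation of $c$, we have $\kappa(T)=kc$ and $f(c,0)=2k+1-n$.
\end{lemma}

\begin{proof}
A local knot would be a summand of a component of the unlink $L$, so there is none. If $T$ were inessential, it would thus be rational. Since $L$ is an unlink, the slope of $T$ would equal $c$ or be a Farey neighbor of $c$. In both cases $L$ would bound disks missing $\eta$.

The given disks, together with Lemma \ref{lem:lower}, show that $f(c,k)=k+1-n$. The same lemma gives $f(c,k+1)>f(c,k)$ and $f(c,k-1)>f(c,k)-1$. By Theorem \ref{thm:flux}(1), this forces $\kappa_c=k$ and determines $f(c,0)$.
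\end{proof}

\begin{lemma}\label{lem:exist}
There are $k$-tight pairs with $n=2$ for all $k\geq2$, and with $n=1$ for all $k\geq1$.
\end{lemma}

\begin{proof}
Let $L=O_1\cup O_2$ be the unlink, with disjoint spanning disks $\Delta_1,\Delta_2$. Reading intersections with these disks identifies $\pi_1(S^3\setminus L)$ with the free group on $y_1,y_2$. Choose $\eta$ from $O_1$ to $O_2$ so that it reads $w=y_2^{k-1}y_1$. The meridians at its ends, based along $\eta$, are $y_1$ and $wy_2w^{-1}$.

Suppose that $\eta$ reads $w'$ with respect to another pair of disks. The two identifications differ by an automorphism that is trivial on homology, and this is inner by Nielsen's theorem \cite{Nielsen}. It fixes $y_1$ and sends $wy_2w^{-1}$ to $w'y_2w'^{-1}$. Hence $w'=y_1^{\,p}\,w\,y_2^{\,q}$ for some $p,q$, and this word has length at least $k$ when $k\geq2$. This settles the case $n=2$. It also supplies an essential tangle $T_*$ whose strands are unknotted.

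For $n=1$, cut the solid torus exterior of the unknot along a meridian disk to get $C=D^2\times[0,1]$. Choose distinct points $p_1,\dots,p_k$ in the interior of $D^2$. Let $\eta_0$ run from $\del D^2\times(0,1)$ to $(p_1,1)$, and let $\eta_k$ run from $(p_k,0)$ to $\del D^2\times(0,1)$, in such a way that $(C,\eta_0\cup\eta_k)\cong T_*$. For $0<i<k$, let $\eta_i$ be a monotone arc from $(p_i,0)$ to $(p_{i+1},1)$, with all arcs disjoint. After regluing, these form an arc $\eta$ that meets the meridian disk coherently $k$ times.

Let $\widetilde\eta$ be a lift to $D^2\times\RR$, and let $\widetilde\eta'$ be its translate by $k$. They visit exactly one common copy of $C$, where they form $T_*$. Outside this copy, they continue by one unknotted arc below and one above. So for large $N$, the tangle $(D^2\times[-N,N],\widetilde\eta\cup\widetilde\eta')$ is homeomorphic to $T_*$. If a meridian disk met $\eta$ fewer than $k$ times, then $\widetilde\eta$ would visit at most $k$ consecutive chambers between its lifts. One of these lifts would separate $\widetilde\eta$ from $\widetilde\eta'$, which is impossible because $T_*$ is essential.
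\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $T_1$ come from a $g$-tight pair with $n=2$, and let $T_2$ come from an $(h-g)$-tight pair with $n=1$. Glue them so that the orientations and the waists match. The result is a knot, and both it and its positive mutant are prime by Lickorish's theorem. By Theorem \ref{thm:flux}(2) and Lemma \ref{lem:tight},
\[x_0=(2g-1)+2(h-g)=2h-1.\]
Since $h-g\leq g$, the pairing of the fluxes is $h-g$ for one of the two knots and $g-h$ for the other. Proposition \ref{prop:gluing} shows that their genera are $g$ and $h$.
\end{proof}

\section{Mutation classes}

Throughout this section, $K$ is a prime knot. We identify a Conway sphere with the corresponding four-holed sphere in $E(K)$, and assume that Seifert surfaces meet each of its boundary circles once. For a surface in a part of $E(K)$ cut off by Conway spheres, $e$ denotes $-\chi$ plus half the number of arcs on $\del E(K)$. This is additive, and it equals $-\chi$ for a whole Seifert surface.

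Circles of a Seifert surface that are trivial on a Conway sphere can be removed by compressing near that sphere and discarding closed components. This does not raise the genus.

\subsection{Clean surfaces}

A \emph{system} is a finite set $\cS$ of disjoint essential Conway spheres, possibly with parallel members. A surface is \emph{clean} along $\cS$ if it meets each member in two arcs and no circles. Let $g(K,\cS)$ be the least genus of a Seifert surface that is clean along $\cS$, and define
\[\gh(K)=\sup_{\cS}\,g(K,\cS).\]

\begin{theorem}\label{thm:ghat}
The number $\gh(K)$ is invariant under mutation along essential Conway spheres, and
\[g(K)\leq\gh(K)\leq2g(K).\]
\end{theorem}

We prove the inequality here and the invariance in the next two subsections.

\begin{proposition}\label{prop:upper}
For every system $\cS$, we have $g(K,\cS)\leq2g(K)$.
\end{proposition}

\begin{proof}
Let $F$ be a Seifert surface of genus $g=g(K)$ with no trivial circles on $\cS$. The remaining circles of $F\cap\cS$ are nontrivial in $\pi_1E(K)$, so none of them bounds a disk in $F$. Cut $F$ along these circles, but not along the arcs. Let $F_0$ be the component containing $\del F$, and let $b$ be the number of its other boundary circles. Then
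\[b-1\leq-\chi(F_0)\leq2g-1.\]
Now cut $F_0$ along its arcs on $\cS$. In the collar on each side of each sphere, remove the boundary circles using annuli and the bands of Lemma \ref{lem:step}. This takes at most $b$ bands in all, and it preserves the isotopy classes of the arcs. Regluing along the arcs gives a clean Seifert surface with $-\chi\leq(2g-1)+b\leq4g-1$.
\end{proof}

\subsection{Removing circles}

In the proof above, each circle had to be paid for. There are two situations in which removing circles lowers the complexity.

\begin{lemma}\label{lem:remove}
Let $F$ be a Seifert surface that is clean along a system $\cU$. Let $Q$ be a Conway sphere disjoint from $\cU$, on which $F$ has trace $\gamma(c,k)$ and no trivial circles. Let $B$ be a side of $Q$ such that $c$ bounds no disk in $B\setminus K$. Suppose that either
\begin{enumerate}
\item $Q$ compresses in $B\setminus K$, or
\item $Q$ and a member of $\cU$ cobound a product region in $B$ containing no other member.
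\end{enumerate}
Then $F\cap B$ can be replaced by a surface $F_B$ that meets $Q$ in $\gamma(c,0)$, is clean along the members of $\cU$ in $B$, has no component with $e<0$, and satisfies
\[e(F_B)\leq e(F\cap B)-|k|.\]
\end{lemma}

\begin{proof}
We may assume that $k\geq0$. A disk component with $e<0$ would produce a disk in $B\setminus K$ bounded by $c$, so none occurs below. Spheres created by compressions are discarded.

In case (1), first join opposite circles by annuli, so that the surface meets $Q$ in exactly $\gamma(c,k)$. Choose a compressing disk $\Delta$ disjoint from the incompressible spheres of $\cU$. Its boundary is not isotopic to $c$. Cutting $Q$ along the two arcs of the trace gives an annulus, and we arrange that $\del\Delta$ crosses this annulus in spanning arcs, each meeting each circle once. Remove the circles of intersection with $\Delta$ by compressions.

If $k>0$, an outermost arc in $\Delta$ cuts off a boundary-compressing disk. The two ends of its arc on $Q$ approach the surface from the same side, so this arc cannot join two of the coherent circles. It therefore joins an arc of the trace to the nearest circle. The boundary compression lowers $e$ by $1$ and changes the trace to $\gamma(c,k-1)$. Repeat this $k$ times.

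In case (2), write the product region as $Q\times[0,1]$, with the clean sphere at level $0$. Make the height function Morse on $F$, with distinct critical values, and monotone on the arcs in $\del E(K)$. Passing a critical value changes the level curve by a birth, a death or a band move. The curves before and after can be made disjoint, cobounding a subsurface, so the proof of Lemma \ref{lem:adjacent} applies to them. Hence there are regular levels $t_0<t_1<\dots<t_k=1$ with trace $\gamma(c,j)$ at level $t_j$.

Remove the trivial circles at these levels. The part of the surface between $t_{j-1}$ and $t_j$ has $e\geq0$. It has four arcs on $\del E(K)$, and its number of boundary circles is congruent to $(j-1)+j+2$ modulo $2$. Thus its value of $e$ is odd, and so is at least $1$. Delete these $k$ parts, join opposite circles at level $t_0$ by annuli, and stretch what remains to fill $B$.
\end{proof}

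A simple closed curve on a Conway sphere is \emph{essential} if it has two punctures on each side.

\begin{lemma}\label{lem:side}
Let $S$ be an essential Conway sphere, let $Q$ be a Conway sphere disjoint from it, and let $B$ be the side of $Q$ not containing $S$. Suppose that an essential curve $a'\subset Q$ is homotopic to an essential curve $a\subset S$ in the part of $E(K)$ outside $B$. Then $Q$ does not compress outside $B$. If $Q$ is inessential, then $B$ contains a rational tangle.
\end{lemma}

\begin{proof}
A compressing disk $\Delta$ outside $B$ can be chosen disjoint from $S$. It splits the group of the outer tangle as a free product, and $a$ is a nontrivial element conjugate into one factor. In particular, $a'$ is not isotopic to $\del\Delta$. In minimal position with $\del\Delta$, the curve $a'$ then reads as a cyclic word of meridians taken alternately from the two factors. Such a word is not conjugate into a factor, which is a contradiction.

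If $Q$ is inessential, it therefore compresses in $B$. It remains to exclude local knots in $B$. Since $K$ is prime, the ball complementary to a local knot would contain an unknotted arc. The exterior of this arc has cyclic fundamental group, so it cannot contain $S$.
\end{proof}

\subsection{Intersecting spheres}

Let $m$ be even and let $\epsilon\colon\ZZ/m\to\{\pm1\}$. Call a pair $\{p,p+m/2\}$ an \emph{axis} of $\epsilon$ if $\epsilon(p+j)=-\epsilon(p-j)$ for $0<j<m/2$.

\begin{lemma}\label{lem:axes}
The function $\epsilon$ has at most two axes.
\end{lemma}

\begin{proof}
For every axis, $\epsilon(p)+\epsilon(p+m/2)=\sum_y\epsilon(y)$. After negating $\epsilon$ if necessary, we may assume that this sum is $0$ or $2$, and label each axis by a point $p$ with $\epsilon(p)=1$. Set $\omega=e^{2\pi i/m}$ in the first case and $\omega=e^{4\pi i/m}$ in the second. Put $v=\sum_y\epsilon(y)\omega^y$. The terms at $p\pm j$ cancel in the real part of $v\omega^{-p}$, so
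\[\operatorname{Re}(v\omega^{-p})=1+\epsilon(p+m/2)\,\omega^{m/2}=2.\]
Distinct axes thus give distinct points $\omega^p$ that lie on both the unit circle and a fixed line.
\end{proof}

\begin{proposition}\label{prop:replace}
For every system $\cS$ and every essential Conway sphere $S$, there is a system $\cU$ containing a sphere isotopic to $S$ such that $g(K,\cS)\leq g(K,\cU)$.
\end{proposition}

\begin{proof}
Isotope $S$ to meet $\cS$ in as few circles as possible. If they are disjoint, take $\cU=\cS\cup\{S\}$. Assume from now on that they intersect.

Every circle of intersection is essential on both spheres containing it. Indeed, suppose a circle bounds a disk with at most one puncture in one sphere. By incompressibility and the parity of its linking number with $K$, it bounds a disk with the same number of punctures in the other. An innermost such disk in $\cS$ and the corresponding disk in $S$ cobound a ball missing the rest of $S$. As in the proof of Lemma \ref{lem:side}, this ball misses $K$ or meets it in an unknotted arc. Pushing $S$ across it would reduce the intersection.

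Let $\cS_0$ consist of the members of $\cS$ that meet $S$, and let $W$ be their union with $S$. We call the circles of intersection \emph{fibers}. They are parallel on $S$, and they cut $W$ into annuli and twice-punctured disks. We call these disks \emph{pages}. Let $N$ be a regular neighborhood of $W$ missing the rest of $\cS$. Each component of $\del N$ is assembled from copies of the annuli and pages, so it is a torus or a Conway sphere. Let $\cV$ consist of $\cS\setminus\cS_0$ and the essential Conway spheres in $\del N$.

Choose a page $D_3$ in a member of $\cS_0$. The fiber $a=\del D_3$ cuts $S$ into twice-punctured disks $D_1,D_2$. Let $Y\subset\operatorname{int}N$ be a regular neighborhood of $D_1\cup D_2\cup D_3$. Its boundary consists of three Conway spheres, one of which is parallel to $S$. Let $\cU$ be obtained by adding the essential ones to $\cV$, and set $u=g(K,\cU)$. We will find a Seifert surface of genus at most $u$ that is clean along $\cS$.

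\smallskip
\emph{Step 1: Some Seifert surface of genus at most $u$, clean along $\cU$, meets $a$ at most twice.}

Among these surfaces, choose $F$ to minimize $m=|F\cap a|$, and suppose that $m>2$. Remove the trivial circles of $F\cap D_i$. No arc of $F\cap D_i$ cuts off an unpunctured disk, since an outermost one would give an isotopy in $Y$ lowering $m$. As $m>2$, some arc has both ends on $a$, and it must separate the punctures. Therefore $F\cap D_i$ consists of two arcs from the punctures to $a$, together with $(m-2)/2$ parallel arcs separating the punctures.

Label $F\cap a$ cyclically by $\ZZ/m$, and let $\epsilon$ record the signs of intersection. The two ends of an arc with both ends on $a$ have opposite signs. So the two points joined to the punctures of $D_i$ form an axis of $\epsilon$. By Lemma \ref{lem:axes}, two of the three disks give the same axis. Their union is a Conway sphere $Q$. It meets $F$ in two arcs, each crossing $a$ once, and in parallel copies of a waist $c$ that crosses $a$ twice. Let $\gamma(c,k)$ be the trace, let $B$ be the side of $Q$ missing the third disk, and let $Q'\subset B$ be the component of $\del Y$ parallel to $Q$.

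We claim that $c$ bounds no disk in the complement of $K$ on either side of $Q$. This is clear if $Q$ is essential. Otherwise we may assume that $Q=D_1\cup D_3$. Lemma \ref{lem:side}, applied to $Q'$, excludes a disk outside $B$ and shows that $B$ contains a rational tangle. If $c$ bounded a disk in $B\setminus K$, then because $c$ meets $a$ twice, this tangle would be a product between $D_1$ and $D_3$. Then $S$ would be isotopic to $D_2\cup D_3$, a push-off of which has fewer intersections with $\cS$. This proves the claim.

Lemma \ref{lem:remove} now applies: case (2) holds if $Q'\in\cU$, and case (1) holds otherwise. Replace $F\cap B$ by $F_B$, lowering $e$ by at least $|k|$. On the other side of $Q$, remove the circles using annuli and $|k|$ bands. Glue the two surfaces along the original arcs of $F\cap Q$, and discard the closed components, none of which is a sphere. The result has genus at most $u$, is clean along $\cU$, and meets $a$ twice. This contradicts the choice of $F$.

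\smallskip
\emph{Step 2: Cleaning along $\cS$.}

Now choose $F$ to minimize $m=|F\cap a|$ among Seifert surfaces of genus at most $u$ that are clean along $\cV$. By Step 1 and parity, $m$ is $0$ or $2$. All fibers lie in one annulus of $S$. Expanding a thin neighborhood of $a$ over this annulus, we arrange that every fiber meets $F$ in $m$ points.

Suppose that $m=2$. Let $Q\in\cS_0$, let $a'\subset Q$ be a fiber, and assume that $F\cap Q$ contains an essential circle $c$. If $c$ is not isotopic to $a'$, then $a'$ meets $c$ at least twice and each arc of $F\cap Q$ at least once, which is too many. If $c$ is isotopic to $a'$, then a parallel copy of $c$ misses $F$. An isotopy in the interior of $N$ then makes $F$ disjoint from $a$, contrary to minimality. So $F$ has only trivial circles on $\cS_0$, and removing them makes $F$ clean along $\cS$.

Suppose that $m=0$. Choose a regular neighborhood $N'\subset\operatorname{int}N$ of $W$, so thin that each Conway sphere $Q_j\subset\del N'$ contains a copy $c_j$ of a fiber missing $F$. The spheres $Q_j$ bound disjoint balls $B_j$ away from $W$. Remove the trivial circles on these spheres. The trace on $Q_j$ has the form $\gamma(c_j,k_j)$, and $c_j$ is nontrivial in $\pi_1E(K)$. In particular, the part of $F$ outside the balls has no component with $e<0$.

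Each $Q_j$ is parallel in $B_j$ to a member of $\cV$, or else it compresses in $B_j$ by Lemma \ref{lem:side}. Lemma \ref{lem:remove} therefore gives surfaces $F_j\subset B_j$, meeting $Q_j$ in $\gamma(c_j,0)$, with
\[\sum_je(F_j)\leq\sum_je(F\cap B_j)\leq-\chi(F).\]
Outside the balls, $K$ consists of two strands in a neighborhood $D\times I\subset N'$ of each page $D$. Join these strands by the band $\delta\times I$, where $\delta\subset D$ is an arc between the punctures. The ends of the bands are exactly the arcs of the traces $\gamma(c_j,0)$. All coorientations agree, since they are determined by the orientation of $K$. Each band has $e=0$, so the union of the bands and the $F_j$ contains a Seifert surface of genus at most $u$. It is clean along $\cS\setminus\cS_0$ and meets $W$ only in the arcs $\delta$. Hence it is clean along $\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ghat}]
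The lower bound is clear, and the upper bound is Proposition \ref{prop:upper}. Let $K'$ be a mutant of $K$ along an essential sphere $S$. It is prime by Lemma \ref{lem:prime}. By Proposition \ref{prop:replace}, there is a system $\cU$ containing $S$, up to isotopy, with $\gh(K)=g(K,\cU)$.

Cutting $E(K)$ and $E(K')$ along $\cU$ gives the same manifolds, so $\cU$ is also a system for $K'$. A clean surface meets $S$ in some $\gamma(c,0)$, which mutation preserves up to an overall change of coorientation. Thus clean surfaces for either knot can be reglued to clean surfaces of the same genus for the other. It follows that
\[\gh(K)=g(K,\cU)=g(K',\cU)\leq\gh(K').\]
The reverse inequality holds by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Here $K$ and $K'$ need not be prime. By Lemma \ref{lem:prime} and the uniqueness of prime decompositions, their summands $K_i$ and $K_i'$ can be matched so that, up to orientation, each pair is related by mutations along essential spheres. The genus is additive, so Theorem \ref{thm:ghat} gives
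\[g(K')=\sum_ig(K_i')\leq\sum_i\gh(K'_i)=\sum_i\gh(K_i)\leq2g(K).\]
The statement about genus $1$ follows by applying Proposition \ref{prop:genusone} to each mutation in turn.
\end{proof}

\begin{remark}
The bound in Theorem \ref{thm:genus2} concerns a single genus 2 mutation. We do not know whether there is a uniform bound for sequences of genus 2 mutations.
\end{remark}

\begin{thebibliography}{DGST10}

\bibitem[BS16]{BS} F. Bonahon and L. Siebenmann, \emph{New geometric splittings of classical knots and the classification and symmetries of arborescent knots}, manuscript, 2016.

\bibitem[DGST10]{DGST} N. Dunfield, S. Garoufalidis, A. Shumakovitch and M. Thistlethwaite, \emph{Behavior of knot invariants under genus 2 mutation}, New York J. Math. \textbf{16} (2010), 99--123.

\bibitem[Gab86]{Gabai} D. Gabai, \emph{Genera of the arborescent links}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339, 1--98.

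\bibitem[HM06]{HM} M. Hirasawa and K. Murasugi, \emph{Genera and fibredness of Montesinos knots}, Pacific J. Math. \textbf{225} (2006), 53--83.

\bibitem[HO89]{HO} A. Hatcher and U. Oertel, \emph{Boundary slopes for Montesinos knots}, Topology \textbf{28} (1989), 453--480.

\bibitem[HS89]{HS} A. Haas and P. Susskind, \emph{The geometry of the hyperelliptic involution in genus two}, Proc. Amer. Math. Soc. \textbf{105} (1989), 159--165.

\bibitem[Kak92]{Kakimizu} O. Kakimizu, \emph{Finding disjoint incompressible spanning surfaces for a link}, Hiroshima Math. J. \textbf{22} (1992), 225--236.

\bibitem[KL05]{KL} S.-G. Kim and C. Livingston, \emph{Knot mutation: 4-genus of knots and algebraic concordance}, Pacific J. Math. \textbf{220} (2005), 87--106.

\bibitem[LC18]{LC} P. Lambert-Cole, \emph{Twisting, mutation and knot Floer homology}, Quantum Topol. \textbf{9} (2018); arXiv:1608.02011.

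\bibitem[Lic81]{Lickorish} W. B. R. Lickorish, \emph{Prime knots and tangles}, Trans. Amer. Math. Soc. \textbf{267} (1981), 321--332.

\bibitem[Nie17]{Nielsen} J. Nielsen, \emph{Die Isomorphismen der allgemeinen, unendlichen Gruppe mit zwei Erzeugenden}, Math. Ann. \textbf{78} (1917), 385--397.

\bibitem[OS04a]{OS-genus} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks and genus bounds}, Geom. Topol. \textbf{8} (2004), 311--334.

\bibitem[OS04b]{OS-mutation} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology, genus bounds, and mutation}, Topology Appl. \textbf{141} (2004), 59--85.

\bibitem[PS12]{PS} P. Przytycki and J. Schultens, \emph{Contractibility of the Kakimizu complex and symmetric Seifert surfaces}, Trans. Amer. Math. Soc. \textbf{364} (2012), 1489--1508.

\bibitem[Rub87]{Ruberman} D. Ruberman, \emph{Mutation and volumes of knots in $S^3$}, Invent. Math. \textbf{90} (1987), 189--215.

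\bibitem[ST88]{ST} M. Scharlemann and A. Thompson, \emph{Finding disjoint Seifert surfaces}, Bull. London Math. Soc. \textbf{20} (1988), 61--64.

\bibitem[Thu86]{Thurston} W. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339, 99--130.

\bibitem[Zib23]{Zib} C. Zibrowius, \emph{On symmetries of peculiar modules; or, $\delta$-graded link Floer homology is mutation invariant}, J. Eur. Math. Soc. \textbf{25} (2023); arXiv:1909.04267.

\end{thebibliography}

\end{document}
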